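\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GK}{GKdim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Simple $\W$-algebras of type $A$]{Simple $\W$-algebras of type $A$ at noncritical levels and their irreducible modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible positive energy modules of the simple vertex algebra $\W_k(sl_n,f)$, for every $n$, every nilpotent element $f$ and every level $k\neq -n$. The case $n=3$, $f=f_\theta$, $k\in\Z_{\ge -1}$ is a theorem of Adamovi\'c and Kontrec. The case $f=0$ covers the affine vertex algebras $L_k(sl_n)$ at all noncritical levels. We also identify the maximal ideal of $\W^k(sl_n,f)$, and deduce that the Hamiltonian reduction of $L_k(sl_n)$ is zero or simple. As an application, the simple Bershadsky--Polyakov algebra is realized inside $L_{k+1}(sl_2)\otimes M(1)$ for all integers $k\ge -1$.
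\end{abstract}
\maketitle

\section{Introduction}

Let $\W^k=\W^k(sl_n,f)$ be the quantum Hamiltonian reduction $H_f(V^k)$ of the universal affine vertex algebra $V^k=V^k(sl_n)$ (cf. \cite{KRW,KW2}), and let $\W_k$ be its simple quotient. Irreducible positive energy $\W^k$--modules correspond to simple modules over the finite $\W$-algebra \cite{DK}, and T. Arakawa determined the characters of the ordinary ones \cite{A1}. It is harder to decide which of them are $\W_k$--modules. This paper treats the following two problems.

\subsection*{A. Classification of irreducible $\W_k$--modules at an arbitrary level}
For the Bershadsky--Polyakov algebra $\W_k(sl_3,f_\theta)$, non-integral admissible levels were settled in \cite{A2,FKR}. Adamovi\'c and Kontrec \cite{AK} settled the integers $k\ge -1$: an irreducible ordinary $\W^k$--module descends to $\W_k$ exactly when its top component has dimension at most $k+2$. Other non-admissible levels for $sl_3$ are studied in \cite{AKR,JS}.

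In higher rank there are classifications for admissible affine vertex algebras \cite{A5}, for exceptional $\W$-algebras \cite{A4,AvE}, and at special non-admissible levels, for instance in \cite{AM,APV}. Shan, Yan and Zhao \cite{SYZ} conjectured that modules over $L_k(\g)$ are governed by affine Kazhdan--Lusztig cells. Very recently, Adamovi\'c, Dai and Sun \cite{ADS} found all levels at which $L_k(\g)$ is quasi-lisse, and Jin \cite{Jin} found the weights and degrees of minimal generators of the maximal ideal of $V^k(sl_n)$. To our knowledge, the modules have not been classified at a general level, even for $f=0$.

\subsection*{B. The maximal ideal of $\W^k$ and realizations of $\W_k$}
A conjecture going back to \cite{KRW,KW3} says that $H_f(L_k(\g))$ is zero or simple. Many cases are known, notably for principal and minimal $f$ and for exceptional $\W$-algebras of type $A$ (see \cite{AvE}). The conjecture gives no description of $\W_k$ when $H_f(L_k(\g))=0$, which happens for $f\ne0$ and $k\in\Z_{\ge0}$. A realization of $\W_k(sl_3,f_\theta)$ at positive integer levels was asked for in \cite{AK}, and found there for $k=1$.

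\medskip
We solve Problem A for all $n$, $f$ and $k\ne -n$. We describe the maximal ideal in the same generality, and obtain a realization at all the levels considered in \cite{AK}.

\subsection*{Classification of irreducible representations}
Let $c=(c_1\ge\dots\ge c_\ell)$ be the transpose of the Jordan type of $f$. We give $\W^k$ the $\Z_{\ge0}$--grading of Section \ref{sec-W}. For $sl_3$ and $f_\theta$ this is the grading used in \cite{AK}.

The top component of an irreducible positive energy $\W^k$--module $M$ is a simple module over the finite $\W$-algebra. Skryabin's equivalence turns it into a simple $sl_n$--module. By Duflo's theorem, this module has the same annihilator as a simple highest weight module, say of highest weight $a-\rho$. We call $a=(a_1,\dots,a_n)$ a \emph{parameter} of $M$. The irreducible ordinary modules constructed in \cite{A1} from a highest weight $a-\rho$ have parameter $a$ (see Subsection \ref{sec-minus}).

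Suppose that $\kappa:=k+n=p/q$ with coprime positive integers $p,q$. Let $\Gamma(a)$ be the graph on $\{1,\dots,n\}$ in which $i<j$ are joined when
$$a_i-a_j\in\mathcal R:=\{r-s\kappa \mid r,s\in\Z,\ 1\le r\le p-1,\ 0\le s\le q-1\}.$$
A clique is a set of pairwise joined vertices. Let $d_r(a)$ be the largest size of a union of $r$ cliques of $\Gamma(a)$.

\begin{theorem}\label{main}
Let $f\in sl_n$ be any nilpotent element.
\begin{itemize}
\item[(1)] Let $k+n=p/q$ as above. An irreducible positive energy $\W^k$--module with parameter $a$ is a $\W_k$--module if and only if
\begin{equation}\label{criterion}
d_r(a)=\min\{\,rp,\ c_1+c_2+\dots+c_{rq}\,\}\quad\text{for all } r\ge1 .
\end{equation}
\item[(2)] If $k+n\notin\Q_{\ge0}$, then $\W^k$ is simple, so all its modules are $\W_k$--modules.
\end{itemize}
\end{theorem}

The proof has the following steps.
\begin{itemize}
\item We show that the maximal ideal of $\W^k$ is the reduction of an ideal of $V^k$. For this we compare the characters of the two reduction functors of \cite{FKW}, moving one column of the Young diagram of $f$ at a time (Section \ref{sec-max}).
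\item To each partition $\nu$ of $n$ with parts at most $p$ we attach the kernel $J_\nu\subset V^k$ of a parabolic Wakimoto homomorphism.
\item We prove that the annihilator in $V^k$ of any simple highest weight module is one of the $J_\nu$. A left cell supplies infinitely many weights on a line with the same annihilator, and we pass to a generic point of that line.
\item Growth of characters shows that $J_\nu$ increases strictly with $\nu$. The criterion \eqref{criterion} selects the largest $\nu$ compatible with $f$.
\end{itemize}

Several of these ideas have earlier sources. Algebraic continuation from an infinite family of spectrally flowed modules is the method of \cite{AK}. The relevance of cells was proposed in \cite{SYZ}, and cells are also used in \cite{Jin}. For maximal parabolic subalgebras, the homomorphisms defining $J_\nu$ are a main tool of \cite{ADS}. The two reductions were compared for admissible modules in \cite{FKW,AvE,Dh}. We also recall an announcement by G. Dhillon and J. F\ae rgeman of related results on simplicity of reductions; we have not seen a written account and do not use it.

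\subsection*{The maximal ideal and a realization of $\W_k$}

\begin{theorem}\label{main2}
Let $k\ne -n$.
\begin{itemize}
\item[(1)] There is an ideal $J\subset V^k$ with $\W_k=H_f(V^k/J)$. In particular, $H_f(L_k(sl_n))$ is zero or isomorphic to $\W_k$.
\item[(2)] If $k+n=p/q>0$, one can take $J=J_\nu$, where $\nu_1+\dots+\nu_r$ is the right hand side of \eqref{criterion}.
\item[(3)] If $k+n=p$ is an integer and $p\ge c_1$, the Miura map induces an embedding
$$\W_k\hookrightarrow M(1)^{\otimes(\ell-1)}\otimes L_{p-c_1}(sl_{c_1})\otimes\dots\otimes L_{p-c_\ell}(sl_{c_\ell}).$$
\end{itemize}
\end{theorem}

Thus $\W_k(sl_3,f_\theta)\subset L_{k+1}(sl_2)\otimes M(1)$ for every integer $k\ge-1$. We do not treat the critical level, associated varieties or fusion rules.

\subsection*{Setup}
\begin{itemize}
\item $\g=sl_n$ with $n\ge2$ and the trace form, $U=U(\g)$, and $\kappa=k+n\ne0$. The rank one Heisenberg vertex algebra is $M(1)$.
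\item $\h=\h^*=\C^n/\C(1,\dots,1)$, $Q$ is the root lattice and $\rho=(n,\dots,1)$. Unless another representative is chosen, coordinates refer to the traceless one. We write $|a|^2=(a|a)$.
\item $E(a)$ and $L(a)$ are the simple modules of highest weight $a-\rho$ over $\g$ and over $\widehat\g$ at level $k$. We put $I(a)=\Ann_U E(a)$. The ideal $J(a)\subset V^k$ consists of the vectors whose fields vanish on $L(a)$.
\item Partitions are padded with zeros and ordered by dominance.
\item A composition $\bn$ of $n$ cuts $\{1,\dots,n\}$ into consecutive blocks, with Young subgroup $S_\bn$. A weight $a$ is \emph{$\bn$--dominant} if $a_i-a_{i+1}\in\Z_{>0}$ whenever $i,i+1$ lie in one block.
\item The $r$-th \emph{row} of $\bn$ consists of the $r$-th elements of all blocks of size at least $r$. We denote by $e_\bn\in\Z[S_n]$ the sum of all permutations which preserve each row.
\end{itemize}

\section{Preliminaries}

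\subsection{Primitive ideals of $U$}
A \emph{column} of $a$ is a subsequence in which each entry exceeds the next by a positive integer. Define the partition $c(a)$ by letting $c_1(a)+\dots+c_r(a)$ be the largest size of a union of $r$ columns. Split $a$ into subwords according to the classes of its entries modulo $\Z$. By Greene's theorem, the parts of $c(a)$ are the column lengths of the Robinson--Schensted tableaux of these subwords. We use the following theorems of Duflo, Joseph and Borho--Kraft (cf. \cite{Ja,Jo}).
\begin{itemize}
\item[(P1)] Every primitive ideal is some $I(a)$. One has $I(a)=I(b)$ if and only if, for each class modulo $\Z$, the subwords of $a$ and $b$ have the same insertion tableau.
\item[(P2)] The associated variety of $U/I(a)$ is the closure of the nilpotent orbit of Jordan type $c(a)^t$. So $\delta(a):=\GK U/I(a)=n^2-\sum_i c_i(a)^2$.
\item[(P3)] If $I(a)\subsetneq I(b)$, then $\delta(b)<\delta(a)$.
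\end{itemize}

Put $D_\bn=n^2-\sum n_i^2$. If $a$ is $\bn$--dominant, then $c(a)$ dominates the decreasing rearrangement of $\bn$. We call $a$ \emph{$\bn$--large} if it is $\bn$--dominant and these two partitions are equal. For $\bn$--dominant $a$ we have $\delta(a)\le D_\bn$, with equality exactly when $a$ is $\bn$--large.

\begin{lemma}\label{unique}
If $a,b$ are $\bn$--large, $a-b\in Q$ and $I(a)=I(b)$, then $a=b$.
\end{lemma}
\begin{proof}
A class modulo $\Z$ occupies the same blocks in $a$ and in $b$. The two subwords have the same insertion tableau. By largeness, its column lengths $\lambda$ are a rearrangement of the sizes of these blocks. Both recording tableaux have a descent at every position which is not the end of a block. Standard tableaux with this property are counted by the Kostka number $K_{\lambda\lambda}=1$. So the subwords coincide.
\end{proof}

\subsection{Numerators and twisting functors}
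Let $K$ be the Grothendieck group of the category $\mathcal O$ of $\g$. It has a basis of classes $[b]$ of Verma modules of highest weight $b-\rho$, and $S_n$ acts by $w[b]=[wb]$. Let $K_{\le D}$, respectively $K_{<D}$, be spanned by the $[E(b)]$ with $\delta(b)\le D$, respectively $\delta(b)<D$.

Let $\mathfrak u_\pm\subset\widehat\g$ be spanned by the modes $y(m)$ with $y\in\g$ and $\pm m>0$. Let $M=\bigoplus_{d\ge0}M_d$ be a graded $V^k$--module with all $M_d\in\mathcal O$, such that the Sugawara operator $L(0)$ acts on $M_d$ as $\Delta+d$. Its \emph{numerator} is the formal sum $m_M=\sum_b m_M(b)[b]$ defined by
\begin{equation}\label{numerator}
\sum_{d}[M_d]\,t^{\Delta+d}=\Pi(t)\sum_b m_M(b)\,[b]\,t^{(|b|^2-|\rho|^2)/2\kappa}.
\end{equation}
Here $\Pi(t)$ is the graded character of $U(\mathfrak u_-)$. It is invertible and $S_n$--invariant. We write $m_a=m_{L(a)}$. The part of $m_a$ supported on $|b|^2=|a|^2$ is $[E(a)]$. We have $m_M=\sum_a[M:L(a)]\,m_a$, and such expansions are unique by triangularity. Set
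$$\Psi(a_1,\dots,a_n)=(a_2,\dots,a_n,a_1-\kappa).$$

Let $s=s_i$ be a simple reflection and $y_i$ a root vector for $-\alpha_i$. If $y_i$ acts injectively on a module $M$, let $T_sM$ be the twist by $s$ of $M[y_i^{-1}]/M$. This is Arkhipov's twisting functor, and it preserves $\mathcal O$ (cf. \cite{AS}).

\begin{lemma}\label{moves}
\begin{itemize}
\item[(1)] $\Psi m_a=m_{\Psi a}$ and $J(\Psi a)=J(a)$.
\item[(2)] If $a_i-a_{i+1}\in\Z_{>0}$, then $sm_a=-m_a$. Otherwise $sm_a$ is the numerator of $T_sL(a)$. In both cases, $J(a)\subset J(b)$ whenever $m_b$ occurs in $sm_a$.
\item[(3)] If $a_i-a_{i+1}\notin\Z$, then $sm_a=m_{sa}$ and $J(sa)=J(a)$.
\end{itemize}
Assertions (2) and (3) also hold with $E(a)$, $[E(a)]$, $I(a)$ in place of $L(a)$, $m_a$, $J(a)$.
\end{lemma}
\begin{proof}
(1) The rotation of the affine Dynkin diagram permutes Verma modules, and simple modules, according to $\Psi$. It is the composite of conjugation by a permutation matrix and a spectral flow, given by an operator $\Delta(h,z)$ of \cite{Li}. Both preserve every ideal of $V^k$.

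(2) In the first case $y_i$ acts locally nilpotently, so the character is $s$--invariant. Otherwise $y_i$ acts injectively. Suppose $y_i$ is injective on $M\in\mathcal O$, and put $X=\ch M/y_iM$. Then
$$\ch M=\frac{X}{1-e^{-\alpha_i}},\qquad \ch T_sM=\frac{e^{-\alpha_i}s(X)}{1-e^{-\alpha_i}},$$
so $[T_sM]=s[M]$. Apply this to each $L(a)_d$. The zero mode of $y_i$ is locally nilpotent on $V^k$ and preserves $J(a)$. Commuting fields past powers of $y_i^{-1}$, we see that $J(a)$ annihilates $L(a)[y_i^{-1}]$, and hence $T_sL(a)$.

(3) By (2), $sm_a$ is a nonempty sum of numerators $m_b$ with $b\in sa+Q$, and each $sm_b$ is again a nonempty sum of numerators of simple modules. Since $s^2=1$, we get $sm_a=m_b$ for a single $b$. Then $|b|^2=|a|^2$ and $s[E(a)]=[E(b)]$. So both $b-sa$ and $a-sb=-s(b-sa)$ are sums of positive roots, which gives $b=sa+j\alpha_i$ with $j\in\Z_{\ge0}$. Equality of norms and non-integrality force $j=0$. Now (2), used twice, gives $J(sa)=J(a)$.

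The proofs for $E(a)$ are the same.
\end{proof}

We call the move in (3) a \emph{free swap}. By (2) and (P3), the subgroups $K_{\le D}$ and $K_{<D}$ are $S_n$--stable, and
\begin{equation}\label{split}
K_{\le D}/K_{<D}=\bigoplus_I K_I\quad\text{as $S_n$--modules}.
\end{equation}
Here $I$ runs over the primitive ideals with $\GK U/I=D$, and $K_I$ has the basis $\{[E(b)]\mid I(b)=I\}$.

\begin{lemma}\label{kill}
$e_\bn K_{<D_\bn}=0$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the partition of row lengths of $\bn$. After conjugation we may replace $e_\bn$ by the sum $e$ of the elements of $S_\lambda$.

Suppose that a block of $\lambda$ contains $i<j$ with $b_i-b_j\in\Z_{>0}$. We may choose this pair with no entry of the same class modulo $\Z$ in between. Free swaps inside the block make the pair adjacent and do not change $e[E(b)]$. Lemma \ref{moves}(2) then gives $e[E(b)]=0$.

So if $e[E(b)]\ne0$, every column of $b$ meets every block of $\lambda$ at most once. Then $c(b)\le\lambda^t$ and $\delta(b)\ge D_\bn$.
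\end{proof}

\section{The vertex algebra $\W^k(sl_n,f)$}\label{sec-W}

Let $c'=(c_\ell,\dots,c_1)$, and let $x\in\h$ have the value $\ell-j$ on the $j$-th block of $c'$. The eigenspaces $\g_j$ of $\operatorname{ad}x$ form a good even grading for $f$, once $f$ is suitably conjugated into $\g_{-1}$. For a $V^k$--module $M$, let $H_f(M)$ be the corresponding BRST cohomology \cite{KRW}. The vertex algebra $\W^k=H_f(V^k)$ is conformal and $\Z_{\ge0}$--graded, with $\W^k_0=\C\mathbf 1$. Hence it has a unique maximal ideal.

On subquotients of $V^k$ the cohomology is concentrated in degree zero, so $H_f$ is exact \cite{A3}. In particular, an ideal $J\subset V^k$ gives an ideal $H_f(J)\subset\W^k$.

\subsection{Characters}
Let $w_c\in S_n$ reverse the order of the blocks of $c'$, keeping the order inside each block. Put
$$\sigma(b)=w_c(b-\kappa x),\qquad \xi=\sigma(\rho),\qquad h(b)=\frac{|b|^2-|\xi|^2}{2\kappa}.$$
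Let $m$ be an $S_c$--antisymmetric formal sum, supported on weights with integral differences inside the blocks of $c$. Define
$$\chi(m)=\prod_{j\ge1}(1-t^j)^{-\dim\g_0}\sum_{b\ c\text{--dominant}}m(b)\,\mathrm{d}(b)\,t^{h(b)},$$
where $\mathrm d(b)$ is the Weyl dimension polynomial of the Levi subalgebra of type $c$. In every use below, each power of $t$ receives finitely many terms.

The Euler--Poincar\'e formula of \cite{KRW} can be written as
\begin{equation}\label{plus}
\ch H_f(M)=\chi(\sigma m_M)\qquad\text{for subquotients $M$ of $V^k$}.
\end{equation}
Indeed, it assigns to the Weyl module with top component $E(\mu)$ the series
$$t^{(|\mu|^2-|\rho|^2)/2\kappa}\ \operatorname{tr}_{E(\mu)}t^{-x}\prod_{\alpha(x)>0}(1-t^{\alpha(x)})\prod_{j\ge1}(1-t^j)^{-\dim\g_0},$$
and Weyl's character formula brings this to the form \eqref{plus}.

Let $r(i)$ be the number of the row of $c$ containing $i$. Up to a nonzero constant, $\mathrm d(b)$ is the $S_c$--antisymmetrization of $\prod_i b_i^{r(i)-1}$. So the sum in $\chi(m)$ is a constant multiple of $\sum_{b}m(b)\prod_ib_i^{r(i)-1}t^{h(b)}$, taken over all $b$. Permutations within rows preserve this monomial and $h(b)$. Therefore
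\begin{equation}\label{factor}
\chi(m)\ \text{ depends only on }\ e_c\,m .
\end{equation}

\subsection{Structure of the Zhu algebra}
The Zhu algebra of $V^k$ is $U$. If $[J]\subset U$ is the image of an ideal $J$, then $J\subset J(a)$ if and only if $[J]\subset I(a)$. The Zhu algebra of $\W^k$ is the finite $\W$-algebra $U(\g,f)$ \cite{DK}. Let $\mathcal S$ be Skryabin's equivalence from $U(\g,f)$--modules to Whittaker $\g$--modules. Hamiltonian reduction sends a two-sided ideal $I\subset U$ to an ideal $I_\dagger\subset U(\g,f)$. The following facts are known.
\begin{itemize}
\item $I_\dagger$ annihilates a module $E$ if and only if $I$ annihilates $\mathcal S(E)$. The ideal $I_\dagger$ is proper if and only if $f$ lies in the associated variety of $U/I$ (cf. \cite{Gi,Lo}).
\item The Zhu algebra of $\W^k/H_f(J)$ is $U(\g,f)/[J]_\dagger$ (cf. \cite[Theorem 8.1]{A4}).
\end{itemize}
Combining them with (P2), we obtain:

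\begin{proposition}\label{zhu}
\begin{itemize}
\item[(1)] An irreducible module with parameter $a$ is annihilated by $H_f(J)$ if and only if $J\subset J(a)$.
\item[(2)] Every parameter $a$ satisfies $c(a)\le c$.
\item[(3)] If $c(a)\le c$, then $H_f(J(a))\ne\W^k$.
\end{itemize}
\end{proposition}

\subsection{Ordinary modules and the vacuum}\label{sec-minus}
For a $V^k$--module $M$, let $M^-$ be the same space, with $y(m)$ for $y\in\g_j$ acting as
$$(w_cy)(m+j)+k(x|y)\delta_{m,0}.$$
The ``$-$'' reduction of $M$ is $H^-(M)=H_f(M^-)$. The next theorem is the main result of \cite{A1}, and its second part relies on \cite{BK}. It is stated in \cite{A1} for Ramond twisted modules, which become untwisted for our grading; see also \cite{AvE}.

\begin{theorem}[\cite{A1}]\label{arakawa}
\begin{itemize}
\item[(1)] $H^-$ is exact on the parabolic category $\mathcal O$ of $\widehat\g$ of type $c$. For a highest weight module $M=\bigoplus_{d\ge0}M_d$ in this category, $H^-(M)$ inherits a $\Z_{\ge0}$--grading. Its degree zero part is the space of Whittaker coinvariants of $M_0$. If $M$ has highest weight $a-\rho$, the graded dimension of $H^-(M)$ is $t^{-h(a)}\chi(m_M)$.
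\item[(2)] Let $a$ be $c$--dominant. If $a$ is $c$--large, then $H^-(L(a))$ is irreducible, with nonzero degree zero part. Otherwise it is zero. Every irreducible ordinary $\W^k$--module is obtained in this way.
\end{itemize}
\end{theorem}

For $c$--large $a$, the ideal $I(a)_\dagger$ annihilates the Whittaker coinvariants of $E(a)$. So a parameter $a'$ of $H^-(L(a))$ satisfies $I(a)\subset I(a')$. Proposition \ref{zhu}(2) and (P3) force equality. Thus $a$ is a parameter of $H^-(L(a))$.

Let $\widehat y$ denote the current $y$ corrected by ghosts. By \cite{KW2}, $\W^k$ lies in the subalgebra of the BRST complex generated by the $\widehat y$ with $y\in\g_{\le0}$. The Miura map is the projection to $x$--weight zero. Its target is the affine vertex algebra of $\g_0$, with level $\kappa-c_j$ on $sl_{c_j}$ and level $\kappa$ on the centre $\mathfrak z$ of $\g_0$. A weight $\zeta\in\mathfrak z$ defines a character of $\g_0$, and hence a one-dimensional module $\C_\zeta$ over the Zhu algebra of $\W^k$. The module $\C_0$ is the top component of $\W_k$.

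\begin{lemma}\label{vacuum}
Let $\zeta\in\mathfrak z$, and let $P_\zeta$ be the parabolic Verma $\g$--module of type $c$ and highest weight $\sigma(\rho+\zeta)-\rho$. Then $P_\zeta$ has exactly one composition factor $E(b)$ with $b$ $c$--large, counted with multiplicity. The top component of $H^-(L(b))$ is $\C_\zeta$.
\end{lemma}
\begin{proof}
The module $P_\zeta$ is induced from a line $\C v$. Let $M$ be the $\widehat\g$--module induced from $P_\zeta$. For a root $\alpha$ with $\alpha(x)>0$, let $\phi_\alpha(z)=\sum\phi_\alpha(r)z^{-r-1}$ be the ghost of $\h$--weight $\alpha$. The mode $\phi_\alpha(r)$ has conformal degree $-r-\alpha(x)$. Put
$$u=\prod_{\alpha(x)>0}\ \prod_{0<r<\alpha(x)}\phi_\alpha(-r)\,\mathbf 1 .$$
The lowest component of the BRST complex of $M^-$ is $U(\g_{>0})v\otimes\bigwedge(\g_{>0})u$, where $\g_{>0}$ acts through the modes of conformal degree zero. It is the Chevalley--Eilenberg complex of a free module of rank one, so its homology is spanned by $v\otimes u$. Theorem \ref{arakawa} now gives the first assertion.

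The line through $v\otimes u$ is $\g_0$--stable, of weight
$$\bigl(\zeta+\rho-w_c^{-1}\rho-nx\bigr)+\sum_{\alpha(x)>0}(\alpha(x)-1)\alpha=\zeta .$$
Here we used $\rho-w_c^{-1}\rho=\sum_{\alpha(x)>0}\alpha$ and $\sum_{\alpha>0}\alpha(x)\alpha=nx$. The vector $v\otimes u$ has the smallest $x$--weight in the lowest component. It is therefore killed by the degree zero modes of all fields of negative $x$--weight. So the Zhu algebra acts on it through the Miura map, and it spans $\C_\zeta$.
\end{proof}

\section{The maximal ideal of $\W^k$}\label{sec-max}

In this section we prove Theorem \ref{main2}(1). The aim is to replace $\sigma m_M$ in \eqref{plus}, for simple $M$, by the numerator of a single simple module.

\subsection{An equivariance property}
For a $\g$--module $M$ and $d\ge0$, let $L_d(M)$ be the image of the map
$$U(\mathfrak u_-)_d\otimes M\longrightarrow U(\mathfrak u_+)_d^*\otimes M$$
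given by the action of $\mathfrak u_+$ on the induced module of level $k$. Then $L_d(E(a))=L(a)_d$. The functor $L_d$ preserves injections and surjections. It commutes with localization at $y_i$ and with twisting by $s_i$.

\begin{lemma}\label{exact}
Let $A=U/I(a)$ and $d\ge0$. There is an ideal $I'\subset U$ with $\GK U/I'<\delta(a)$ which annihilates the kernel of $L_d(M)/L_d(M')\to L_d(M/M')$, for all $A$--modules $M'\subset M$.
\end{lemma}
\begin{proof}
Let $F=U(\mathfrak u_+)_d^*$, and consider the $(U,A)$--bimodules $N=L_d(A)\subset P=F\otimes A$. By naturality, $L_d(M)$ is the image of $N\otimes_AM\to P\otimes_AM$. Let $T(M)$ be the kernel of this map. Since $L_d(M)/L_d(M')$ is a quotient of $N\otimes_A(M/M')$, the kernel in the statement is a quotient of $T(M/M')$. So it suffices to annihilate all $T(M)$.

The ring $B=\End_A(P)=\End(F)\otimes A$ is prime and Noetherian, and $R=\{r\in B\mid rP\subset N\}$ is a right ideal. By \cite[Proposition 2.3.5]{MR}, a right ideal $R$ of such a ring contains an element $r_0$ whose right annihilator meets $R$ trivially. Then $r_0$ is injective on $N$. Indeed, any $y\in N$ is the first column of a matrix in $R$ whose other columns are zero.

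Let $\bar B\subset\End_A(N)$ consist of the restrictions of those elements of $B$ which preserve $N$. It contains the image of $U$, and the image $\bar R$ of $R$ is a two-sided ideal in it. As a right $U$--module, $\bar B$ is a subquotient of $B$. So it is finitely generated, of Gelfand--Kirillov dimension at most $\delta(a)$. Left multiplication by $r_0$ is an injective endomorphism of this module. By additivity of the Bernstein multiplicity,
$$\GK\bar B/\bar R\le\GK\bar B/r_0\bar B<\delta(a),$$
where the zero module has dimension $-\infty$.

Let $I'$ be the preimage of $\bar R$ in $U$. Then $U/I'$ embeds in $\bar B/\bar R$. An element of $I'$ acts on $N$ by a map of the form $N\subset P\to N$, so it annihilates $T(M)$.
\end{proof}

Define a linear map $\Lambda_d:K\to K$ by $\Lambda_d[E(a)]=[L(a)_d]$. It preserves $K_{\le D}$ and $K_{<D}$, because tensoring with a finite-dimensional module does not raise $\delta$.

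\begin{proposition}\label{equiv}
The map induced by $\Lambda_d$ on $K_{\le D}/K_{<D}$ commutes with $S_n$.
\end{proposition}
\begin{proof}
Let $E=E(a)$ with $\delta(a)=D$, and let $s=s_i$. If $y_i$ is locally nilpotent on $E$, then $s$ acts as $-1$ on both $[E]$ and $[L_d(E)]$.

Otherwise, apply Lemma \ref{exact} to the $U/I(a)$--modules $E\subset E[y_i^{-1}]$, and then to a composition series of $T_sE$. Modulo $K_{<D}$ we get
$$s[L_d(E)]=[T_sL_d(E)]\equiv[L_d(T_sE)]\equiv\Lambda_d[T_sE]=\Lambda_d(s[E]).\qedhere$$
\end{proof}

\subsection{Moving the columns}
The next lemma is an affine version of the fact that dual canonical bases do not depend on the order of the columns (cf. \cite{B}).

\begin{lemma}\label{flip}
Let $w\in S_n$ rearrange the blocks of a composition $\bn'$ into those of $\bn$, keeping the order inside each block. Let $a$ be $\bn'$--dominant. Then either $e_\bn wm_a=0$, or $e_\bn wm_a=\pm e_\bn m_b$ for an $\bn$--large weight $b\in wa+Q$.
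\end{lemma}
\begin{proof}
Put $D=D_\bn=D_{\bn'}$. If $a$ is not $\bn'$--large, all $w[L(a)_d]$ lie in $K_{<D}$. Then $e_\bn wm_a=0$ by Lemma \ref{kill} and \eqref{numerator}.

Let $a$ be $\bn'$--large. The class $w[E(a)]$ is $S_\bn$--antisymmetric and supported on $wa+Q$. It is therefore an integral combination of classes of parabolic Verma modules, and so of classes $[E(b)]$ with $\bn$--dominant $b\in wa+Q$. By \eqref{split} and Lemma \ref{unique},
$$w[E(a)]\equiv z[E(b)]\pmod{K_{<D}}$$
for a single $\bn$--large $b$ and an integer $z\ne0$. The same argument for $w^{-1}$ and $b$ shows that $z=\pm1$.

Proposition \ref{equiv} gives $w[L(a)_d]\equiv z[L(b)_d]$ for all $d$. Apply $e_\bn$, use Lemma \ref{kill}, and cancel $\Pi(t)$ in \eqref{numerator}.
\end{proof}

\begin{proposition}\label{transport}
Assume that $E(\mu)$ is finite-dimensional. Then either $e_c\sigma m_\mu=0$, or $e_c\sigma m_\mu=\pm e_cm_{b(\mu)}$ for a $c$--large weight $b(\mu)\in\sigma(\mu)+Q$.
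\end{proposition}
\begin{proof}
Write $c'=(n_1\le\dots\le n_\ell)$ and $N_j=n_1+\dots+n_j$. For $0\le j<\ell$ put
$$\bn_j=(n_1,\dots,n_j,n-N_j),\qquad e_j=e_{\bn_j}.$$
Let $\tau_j$ subtract $\kappa$ from the first $N_j$ coordinates. Then $\sigma=w_c\tau_{\ell-1}\cdots\tau_1$.

We claim that $e_j\tau_j\cdots\tau_1m_\mu$ is either zero, or equal to $\pm e_jm_b$ for an $\bn_j$--dominant $b\in\tau_j\cdots\tau_1\mu+Q$. For $j=0$ take $b=\mu$.

Assume the claim for $j-1$. Since $n_1\le\dots\le n_j$, the permutations occurring in $e_{j-1}$ move only the first $N_j$ positions, and they preserve the rows of $\bn_j$. Hence $e_{j-1}$ commutes with $\tau_j$, and $e_j\in\Z[S_n]e_{j-1}$. It follows that $e_j\tau_j\cdots\tau_1m_\mu$ is zero or $\pm e_j\tau_jm_b$, with $b$ from the previous step.

Now $\tau_j=w\Psi^{N_j}$, where $w$ rearranges $\bn'=(n-N_j,n_1,\dots,n_j)$ into $\bn_j$. The weight $a=\Psi^{N_j}b$ is $\bn'$--dominant, and $\tau_jm_b=wm_a$ by Lemma \ref{moves}(1). So Lemma \ref{flip} proves the claim for $j$.

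Finally, $\bn_{\ell-1}=c'$ and $w_ce_{c'}=e_cw_c$. One more application of Lemma \ref{flip}, with $w=w_c$, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main2}(1) and Theorem \ref{main}(2)}
If $\kappa\notin\Q_{\ge0}$, then $V^k$ is simple \cite{GK}. If $\kappa\in\Q_{>0}$, then $h$ has finite sublevel sets on $\xi+Q$. In both cases we may apply $\chi\circ\sigma$ termwise to
\begin{equation}\label{JH}
\sum_{y\in S_n}\operatorname{sgn}(y)[y\rho]=m_{V^k}=\sum_\mu[V^k:L(\mu)]\,m_\mu .
\end{equation}
This gives $\ch\W^k=\sum_\mu[V^k:L(\mu)]\ch H_f(L(\mu))$.

Use \eqref{plus}, \eqref{factor} and Proposition \ref{transport}. If $e_c\sigma m_\mu=0$, then $H_f(L(\mu))=0$. Otherwise $\ch H_f(L(\mu))=\pm\chi(m_{b(\mu)})$. By Theorem \ref{arakawa}, the series $\chi(m_{b(\mu)})$ starts with a positive multiple of $t^{h(b(\mu))}$. So the sign is $+$, and $h(b(\mu))\in\Z_{\ge0}$. Since $\W^k_0=\C\mathbf 1$, exactly one composition factor $L(\mu)$ has $h(b(\mu))=0$, and its multiplicity is one. Fix this $\mu$ and put $b=b(\mu)$.

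Choose ideals $J\subset J'$ of $V^k$ with $J'/J\cong L(\mu)$. The vacuum lies in $H_f(J')$ but not in $H_f(J)$. Hence $H_f(J')=\W^k$, and
\begin{equation}\label{quot}
\ch H_f(V^k/J)=\chi(m_b).
\end{equation}

It remains to identify $b$. Apply $e_c\sigma$ to \eqref{JH} and keep the terms on which $h$ vanishes. We have $h(\sigma(y\rho))=(\rho-y\rho\,|\,x)$, which is zero exactly for $y\in S_{c'}$. So the left side gives $e_c[P_0]$, and the right side gives $e_c[E(b)]$. Let $E(b_0)$ be the $c$--large composition factor of $P_0$ from Lemma \ref{vacuum}. By Lemma \ref{kill},
$$e_c[E(b_0)]=e_c[E(b)].$$
This class is nonzero, since it determines the constant term of \eqref{quot}. It does not lie in $K_{<D_c}$, because $e_c$ kills $K_{<D_c}$ and $e_c^2$ is a positive multiple of $e_c$. Now \eqref{split} gives $I(b)=I(b_0)$. Both weights lie in $\xi+Q$, so $b=b_0$ by Lemma \ref{unique}.

By Lemma \ref{vacuum} and Zhu's correspondence, $H^-(L(b_0))\cong\W_k$. Thus $\ch\W_k=\chi(m_b)$, and by \eqref{quot} the surjection $H_f(V^k/J)\to\W_k$ is an isomorphism.

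Since $J$ is proper, $H_f(L_k(sl_n))$ is a quotient of $\W_k$. If $\kappa\notin\Q_{\ge0}$, then $J=0$ and $\W^k=\W_k$. \qed

\section{Annihilators of highest weight $V^k$--modules}

From now on $\kappa=p/q$ with coprime positive integers $p,q$.

\subsection{Setup}
We have $\kappa-\mathcal R=\mathcal R$, and $\mathcal R\setminus\Z$ is stable under change of sign. So $\Psi$ and free swaps do not change $\Gamma(a)$, up to relabelling. By Lemma \ref{moves}, they do not change $J(a)$ either.

A \emph{packet} of $a$ is the set of positions whose entries lie in a given class modulo $\frac1q\Z$. Each clique lies in a packet and is a union of at most $q$ columns. A clique has at most $p$ elements, since $q\mathcal R$ consists of integers not divisible by $p$. Hence
\begin{equation}\label{bound}
d_r(a)\le\min\{rp,\ c_1(a)+\dots+c_{rq}(a)\}.
\end{equation}
Note also that the numbers $d_r$ of a disjoint union of graphs are determined by those of the pieces.

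\subsection{The ideals $J_\nu$}
Let $\nu=(\nu_1,\dots,\nu_l)$ be a partition of $n$ with $\nu_1\le p$. Let $\mathcal D_\nu$ be the $\beta\gamma$ system with one pair of fields for each root in the nilradical of the standard parabolic subalgebra of type $\nu$. Set
$$\A_\nu=\mathcal D_\nu\otimes M(1)^{\otimes(l-1)}\otimes\bigotimes_{j=1}^lL_{\kappa-\nu_j}(sl_{\nu_j}).$$
This vertex algebra is simple. The parabolic Wakimoto homomorphism \cite[Section 6.3]{F}, followed by the projections to the simple quotients, is a homomorphism $V^k\to\A_\nu$ preserving degrees and $\h$--weights. We denote its kernel by $J_\nu$.

Suppose that the blocks of $\nu$ are cliques of $\Gamma(a)$. By the definition of $\mathcal R$, the $j$-th block of $a$ is then a regular dominant shifted weight for $\widehat{sl}_{\nu_j}$, whose integral root system is isomorphic to that of the vacuum. The level $\kappa-\nu_j$ is admissible. By \cite{A5}, such weights are exactly the shifted highest weights of the simple $L_{\kappa-\nu_j}(sl_{\nu_j})$--modules in category $\mathcal O$.

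Tensoring these simple modules with $\mathcal D_\nu$ and a Fock module, we obtain an $\A_\nu$--module $\mathbb W(a)$ of highest weight $a-\rho$. Its numerator is the product of the numerators of the blocks. Since $L(a)$ is a subquotient of $\mathbb W(a)$, we have
\begin{equation}\label{wak}
J_\nu\subset J(a).
\end{equation}

\begin{lemma}\label{generic}
Assume that every packet of $a$ is a clique, and let $\nu$ be the partition of packet sizes. Then $J(a)=J_\nu$ and $d_r(a)=\nu_1+\dots+\nu_r$. If the packets are the blocks of $\nu$, then $L(a)\cong\mathbb W(a)$.
\end{lemma}
\begin{proof}
The formula for $d_r$ is clear. After free swaps, we may assume that the packets are the blocks of $\nu$. The weight $a$ is regular dominant for $\widehat\g$, and its integral Weyl group is the product of those of the blocks. By the Kac--Wakimoto formula \cite{KW1}, $m_a=\sum_y\operatorname{sgn}(y)[ya]$, where $y$ runs over this group. The same formula for the blocks shows that this is the numerator of $\mathbb W(a)$. So $L(a)\cong\mathbb W(a)$. A nonzero module over the simple vertex algebra $\A_\nu$ is faithful, whence $J(a)=J_\nu$.
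\end{proof}

\subsection{Algebraic continuation along a left cell}

\begin{lemma}\label{cont}
If $J(a+z\eta)=J(a)$ for infinitely many $z\in\C$, then this holds for all $z$ outside a countable set.
\end{lemma}
\begin{proof}
An ideal of $V^k$ either annihilates $L(b)$ or maps it onto itself. Hence $v\in J(b)$ if and only if, for all $u\in U(\widehat\g)$, the zero mode of $uv$ has vanishing diagonal matrix coefficient at the highest weight vector. These coefficients are linear in $v$ and polynomial in $b$. So $J(a)\subset J(a+z\eta)$ for all $z$. Each $V^k_d$ is finite-dimensional, so by semicontinuity of rank, equality holds in degree $d$ outside a finite set of $z$.
\end{proof}

Let $\widetilde S_m$ be the affine symmetric group, viewed as a group of permutations of $\Z$. Call a set of residues modulo $m$ an \emph{antichain} for $w$ if $w^{-1}$ is increasing on its preimage in $\Z$. We need the following facts about cells.
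\begin{itemize}
\item[(C1)] If $w'\le_Lw$, then the right descent set of $w'$ contains that of $w$. If the lengths add in a product $yw$, then $yw\le_Lw$ \cite{KL}.
\item[(C2)] If $w'\le_Lw$ and both lie in one two-sided cell, then they lie in one left cell \cite{L2}.
\item[(C3)] Two elements lie in one two-sided cell if and only if, for every $r$, their largest unions of $r$ antichains have the same size. This is the theorem of Shi and Lusztig \cite{Sh,L1}, in the dual form given by \cite{Gr}.
\item[(C4)] Every left cell other than $\{1\}$ is infinite. This follows from the parametrizations of cells in \cite{Xi,CPY}.
\end{itemize}

\begin{proposition}\label{splitting}
Assume that some packet of $a$ is not a clique. Then there is a weight $a'$ with one more packet, such that $J(a')=J(a)$ and $d_r(a')=d_r(a)$ for all $r$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to integers.} After free swaps and a choice of representative, $a=(u,v)$. Here $u\in(\frac1q\Z)^m$ is the given packet, and no entry of $v$ lies in $\frac1q\Z$. Applying $\Psi$ and swapping the last entry back past $v$ replaces $u$ by $(u_2,\dots,u_m,u_1-\kappa)$.

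Swap the first non-integer entry of $u$ to the front and apply this operation. Since $\kappa$ generates $\frac1q\Z/\Z$, finitely many repetitions give $u\in\Z^m$. Then $i<j\le m$ are joined exactly when $0<u_i-u_j<p$. Applying the operation $q$ times to the same entry shows that
$$\Psi_p:(u_1,\dots,u_m,v)\mapsto(u_2,\dots,u_m,u_1-p,v)$$
is, on such weights, a composite of $\Psi$'s and free swaps.

Extend $u$ to $\Z$ by $u_{i+m}=u_i-p$, and let $\widetilde S_m$ act by $(wu)_i=u_{w^{-1}(i)}$. Its generators $s_1,\dots,s_{m-1}$ belong to $S_n$, and $s_0=\Psi_p^{-1}s_{m-1}\Psi_p$. By Lemma \ref{moves}, for every generator $s$,
\begin{equation}\label{occurs}
m_{(u',v)}\text{ occurs in }s\,m_{(u,v)}\ \Longrightarrow\ J(u,v)\subset J(u',v).
\end{equation}

\emph{Step 2: constancy on left cells.} Write $u=w\lambda$ with $\lambda_1\ge\dots\ge\lambda_m\ge\lambda_1-p$. The stabilizer $W_\lambda$ of $\lambda$ is a finite standard parabolic subgroup. Call $w$ \emph{maximal} if it is the longest element of $wW_\lambda$, and choose $w$ maximal. By (C1), every $w'\le_Lw$ is maximal.

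For maximal $w$ and integers $i<j$, we have $u_i>u_j$ if and only if $w^{-1}(i)<w^{-1}(j)$. So the cliques in $u$ are the antichains for $w$. In particular $w\ne1$. By (C3), the numbers $d_r(w'\lambda,v)$ are constant for $w'$ in the left cell of $w$.

Let $C_y=\sum_{y'}P_{y',y}(1)\,y'$ be the Kazhdan--Lusztig basis of $\Z[\widetilde S_m]$. Let $C_y^*$ be the dual functionals, written as formal sums of group elements. The integral Weyl group of $a$ is the product of $\widetilde S_m$ and a group acting on $v$. The positive level character formula of Kashiwara and Tanisaki \cite[Theorem 1.1]{KT} says that
$$m_{(y\lambda,v)}=C_y^*[\lambda]\otimes m'\qquad\text{for maximal }y,$$
where $m'$ depends only on $v$. If $y$ is not maximal, then $C_y^*(1+s')=0$ for some simple reflection $s'\in W_\lambda$, so $C_y^*[\lambda]=0$.

Let $y\ne y'$ be maximal, and suppose that $C_y$ occurs in $(1+s)C_{y'}$. Then $C^*_{y'}$ occurs in $sC_y^*$, so $m_{(y'\lambda,v)}$ occurs in $s\,m_{(y\lambda,v)}$. By \eqref{occurs}, $J(y\lambda,v)\subset J(y'\lambda,v)$. Any two elements of a left cell are connected, in both directions, by chains of such steps inside the cell. Thus $J(w'\lambda,v)$ is also constant on the left cell of $w$.

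\emph{Step 3: an infinite family.} By (C4) this cell is infinite. The vectors $w'\lambda$ have a fixed sum of entries, and $W_\lambda$ is finite, so their ranges are unbounded. After changing $w$ within its cell, we may therefore assume that there is a proper nonempty subset $F\subset\{1,\dots,m\}$ with
$$u_i-u_j>p\qquad(i\in F,\ j\notin F).$$
Define $\eta\in\Z^m$ by $\eta_i=m-|F|$ for $i\in F$ and $\eta_i=-|F|$ otherwise. For $N\ge0$, let $t_N\in\widetilde S_m$ be the translation by $Np\eta$.

The length of an element counts the hyperplanes $u_i-u_j\in p\Z$ which separate its alcove from the fundamental one. The alcove of $w$ has $u$ in its closure. So for each pair $i\in F$, $j\notin F$, the translation $t_N$ moves this alcove across $Nm$ further hyperplanes, away from the fundamental alcove. It crosses no others. Hence the lengths add in $t_Nw$, and $t_Nw\le_Lw$.

The vectors $u$ and $t_Nw\lambda=u+Np\eta$ have the same graph. By (C3) and (C2), $t_Nw$ lies in the left cell of $w$. So $J(u+Np\eta,v)=J(a)$ for all $N\ge0$.

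By Lemma \ref{cont}, the weight $a'=(u+z\eta,v)$ satisfies $J(a')=J(a)$ for $z$ outside a countable set. Outside a larger countable set, its packets are $F$, $\{1,\dots,m\}\setminus F$ and the packets of $v$. Then $\Gamma(a')=\Gamma(u,v)$, and the proof is complete.
\end{proof}

Applying Proposition \ref{splitting} until Lemma \ref{generic} applies, we obtain:

\begin{theorem}\label{ann}
For every $a\in\h^*$, the numbers $d_r(a)$ are the partial sums of a partition $\nu(a)$ of $n$ with parts at most $p$, and $J(a)=J_{\nu(a)}$.
\end{theorem}

\subsection{Comparison of the ideals $J_\nu$}

\begin{lemma}\label{growth}
As $N\to\infty$,
$$\log\dim(V^k/J_\nu)_{\le N}\sim\pi\sqrt{2g_\nu N/3},\qquad g_\nu=n^2-1-\frac1{pq}\sum_j(\nu_j^3-\nu_j).$$
If $g_\nu=0$, both sides vanish.
\end{lemma}
\begin{proof}
Write $\A_\nu=\C[\gamma(0)]\otimes\A^\circ$, where the first factor is generated by the degree zero modes of the fields $\gamma$. Put $G(N)=\dim\A^\circ_{\le N}$. For $m\le p$, the character of $L_{\kappa-m}(sl_m)$ at $t=e^{-\epsilon}$ has logarithm $(\pi^2g/6+o(1))/\epsilon$ as $\epsilon\downarrow0$, where $g=(m^2-1)(1-\frac m{pq})$ (cf. \cite{KW1,AvEM}). Each $\beta\gamma$ pair contributes $2$ to $g$, and each copy of $M(1)$ contributes $1$. The total is $g_\nu$. The Hardy--Ramanujan Tauberian theorem gives $\log G(N)\sim\pi\sqrt{2g_\nu N/3}$. It remains to show that $G(N)$ and $\dim(V^k/J_\nu)_{\le N}$ bound each other up to polynomial factors.

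The $\h$--weights of $V^k_{\le N}$ and of $\A^\circ_{\le N}$ have heights in $[-nN,nN]$, and each $\gamma(0)$ lowers the height. So the image of $V^k_{\le N}$ in $\A_\nu$ has degree at most $2nN$ in the $\gamma(0)$. This gives one bound.

For the other, choose $a$ whose packets are the blocks of $\nu$, with the entries in each block decreasing by steps of $1$. By Lemma \ref{generic}, $L(a)$ is a $V^k/J_\nu$--module, and it coincides with $\A_\nu$ as a graded space up to a shift of weights. Consider the map
$$\Theta:V^k\otimes E(a)\to\prod_dL(a)_d,\qquad v\otimes e\mapsto Y(v,1)e.$$
For $y\in\g$ and $r\ge1$, put $\widetilde y_r=\sum_{j\ge r}\binom{j-1}{r-1}y(-j)$. The formula for normally ordered products gives
$$\widetilde y_r\,\Theta(v\otimes e)=\Theta(y(-r)v\otimes e)+(-1)^r\,\Theta(v\otimes ye).$$
By induction, $\widetilde y^{\,1}_{r_1}\cdots\widetilde y^{\,j}_{r_j}e$ lies in $\Theta(V^k_{\le d}\otimes E(a))$, where $d=\sum r_i$. Its component of degree $d$ is $y^1(-r_1)\cdots y^j(-r_j)e$. We obtain a weight preserving surjection
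$$(V^k/J_\nu)_{\le d}\otimes E(a)\longrightarrow L(a)_d .$$
To reach $\A^\circ_d$ for $d\le N$, we need only vectors of $E(a)$ at depth at most $2nN$ below the highest weight. They span a space whose dimension is bounded by a polynomial in $N$. This gives the other bound.
\end{proof}

\begin{proposition}\label{order}
If $\nu<\nu'$ are partitions of $n$ with parts at most $p$, then $J_\nu\subsetneq J_{\nu'}$.
\end{proposition}
\begin{proof}
We may assume that $\nu'$ arises from $\nu$ by replacing $\nu_i,\nu_j$ with $\nu_i+1,\nu_j-1$, where $i<j$. In particular $\nu_i<p$. Choose $a$ with $i$-th block $(\nu_i,\dots,2,1)$ and $j$-th block $(\nu_j-1,\dots,1,0)$. Let the other blocks be cliques, each forming its own packet.

The entries of a clique are distinct. So the largest clique in the union of the two chosen blocks has $\nu_i+1$ elements, with entries $\nu_i,\dots,1,0$. Two cliques cover this union. Hence $\nu(a)=\nu'$, and \eqref{wak} and Theorem \ref{ann} give $J_\nu\subset J_{\nu'}$. The inclusion is strict by Lemma \ref{growth}, since $g_{\nu'}<g_\nu$.
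\end{proof}

\section{Irreducible $\W_k$--modules and a realization of $\W_k$}

\subsection{Proof of Theorem \ref{main}(1) and Theorem \ref{main2}(2)}
The right hand side of \eqref{criterion} is a nondecreasing concave function of $r\ge0$, which is $0$ at $r=0$ and eventually equals $n$. So it is the sequence of partial sums of a partition $\nu^*$ of $n$, and $\nu_1^*\le p$.

We first show that $H_f(J_{\nu^*})$ is a proper ideal. For each $j$, choose integers $0\le s_1\le\dots\le s_{\nu_j^*}\le q-1$ such that each of $0,\dots,q-1$ occurs $\lfloor\nu_j^*/q\rfloor$ or $\lceil\nu_j^*/q\rceil$ times. Let the $j$-th block of $a$ be
$$(z_j-i+s_i\kappa)_{1\le i\le\nu_j^*},$$
with generic $z_j\in\C$. These blocks are the packets of $a$, and they are cliques. So $J(a)=J_{\nu^*}$.

The parts of $c(a)$ are the multiplicities just chosen. Put $C_j=c_{(j-1)q+1}+\dots+c_{jq}$. Then $\nu^*\le(C_1,C_2,\dots)$. Writing $y_+=\max\{y,0\}$, we have for every integer $N\ge0$
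$$\sum_i(c_i(a)-N)_+=\sum_j(\nu^*_j-qN)_+\le\sum_j(C_j-qN)_+\le\sum_i(c_i-N)_+ .$$
This means that $c(a)\le c$. By Proposition \ref{zhu}(3), $H_f(J_{\nu^*})\ne\W^k$.

Next, let $a$ be a parameter of any irreducible positive energy $\W^k$--module. Proposition \ref{zhu}(2) and \eqref{bound} give $\nu(a)\le\nu^*$. By Theorem \ref{ann} and Proposition \ref{order},
\begin{equation}\label{last}
J(a)\subset J_{\nu^*},\quad\text{with equality if and only if }\nu(a)=\nu^*.
\end{equation}

Let $J$ be the ideal from Theorem \ref{main2}(1), and let $a_0$ be a parameter of the module $\W_k$. By Proposition \ref{zhu}(1) and \eqref{last}, $J\subset J(a_0)\subset J_{\nu^*}$. So the proper ideal $H_f(J_{\nu^*})$ contains the maximal ideal $H_f(J)$, and the two are equal. This proves Theorem \ref{main2}(2).

By Proposition \ref{zhu}(1), a module with parameter $a$ is now a $\W_k$--module if and only if $J_{\nu^*}\subset J(a)$. By \eqref{last} this means $\nu(a)=\nu^*$, which is \eqref{criterion}. \qed

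\begin{corollary}
Let $k\ne-n$. Then $\W^k(sl_n,f)$ fails to be simple exactly when $k+n=p/q$ with coprime positive integers $p,q$ such that $p\ge2$, and either $q\ge2$ or $f$ is not principal.
\end{corollary}
\begin{proof}
By Theorem \ref{main}(2) we may assume $\kappa=p/q>0$. The stated condition says that $\nu_1^*\ge2$. If it fails, then $J_{\nu^*}=0$, because the ordinary Wakimoto homomorphism is injective \cite{F}.

If it holds, take $a$ with all differences irrational. Then $I(a)$ is a maximal ideal and $I(a)_\dagger$ is proper, so $a$ is a parameter. It violates \eqref{criterion}, since $d_1(a)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}(3)}
Here $q=1$ and $\nu^*=c$. Let $\mathcal B$ be the simple vertex algebra on the right side of the asserted embedding. The Miura map gives a homomorphism $\W^k\to\mathcal B$. For generic $\zeta\in\mathfrak z$, let $\mathcal B_\zeta$ be the $\mathcal B$--module obtained by replacing the Heisenberg factor with its Fock module of weight $\zeta$.

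The packets of $a=\sigma(\rho+\zeta)$ are the blocks of $c$. They are cliques, since $c_1\le p$. So $a$ is $c$--large and $\nu(a)=c$. By Theorem \ref{main} and Lemma \ref{vacuum}, $H^-(L(a))$ is an irreducible $\W_k$--module with top component $\C_\zeta$. It is therefore a subquotient of the $\W^k$--module $\mathcal B_\zeta$.

The numerator $m_a$ was computed in the proof of Lemma \ref{generic}. By the Weyl--Kac formula, $t^{-h(a)}\chi(m_a)$ is the graded dimension of $\mathcal B_\zeta$. Thus $\mathcal B_\zeta\cong H^-(L(a))$, and the maximal ideal of $\W^k$ annihilates $\mathcal B_\zeta$. Since $\mathcal B_\zeta$ is a faithful $\mathcal B$--module, this ideal maps to zero in $\mathcal B$. The induced map is injective, because $\W_k$ is simple. \qed

\subsection{Examples}

\begin{remark}
Let $n=3$, $c=(2,1)$ and $p=k+3\in\Z_{\ge2}$. A weight is $c$--large when $a_1-a_2\in\Z_{>0}$ and $a_2-a_3\notin\Z_{>0}$. For such $a$, condition \eqref{criterion} says that $\Gamma(a)$ has an edge.

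The parabolic Verma module of highest weight $a-\rho$ has Whittaker coinvariants of dimension $a_1-a_2$. It is simple unless $a_3\in\{a_2+1,\dots,a_1-1\}$, and in that case its other factor is $E(a_3,a_2,a_1)$. So the top component of $H^-(L(a))$ has dimension $a_1-a_3$ in that case, and $a_1-a_2$ otherwise. Either way, $\Gamma(a)$ has an edge exactly when this dimension is at most $k+2$.

In the notation of \cite{AK}, the dimension of the top component of $L(x,y)$ is the least $i$ with $h_i(x,y)=0$. We thus recover \cite[Theorem 1.1]{AK}.
\end{remark}

\begin{remark}
For $f=0$, the module $L(a)$ is an $L_k(sl_n)$--module if and only if $d_r(a)=\min\{rp,n\}$ for all $r$. For $p\ge n$ this is the type $A$ case of \cite{A5}, which was used in the proof. For $n=4$ and $k=-5/2$ it asks for a clique with three elements. There are four choices of positions, and four admissible weights of $\widehat{sl}_3$ at level $-3/2$ for each. This gives sixteen lines of highest weights, the number found in \cite{APV}.
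\end{remark}

\end{document}
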